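\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\mfJ}{\mathfrak{J}}
\newcommand{\mfH}{\mathfrak{H}}
\newcommand{\mfX}{\mathfrak{X}}
\newcommand{\mfk}{\mathfrak{k}}
\newcommand{\bfJ}{\mathbf{J}}
\newcommand{\sfm}{\mathsf{m}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\cInd}{c-Ind}
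\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Singleton supercuspidal $L$-packets over dyadic fields]{Singleton supercuspidal $L$-packets of symplectic groups over dyadic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finite extension of $\Q_2$.
For every irreducible $(2n+1)$-dimensional orthogonal representation of the Weil group of $F$ with trivial determinant, we construct the corresponding supercuspidal representation of $\Sp_{2n}(F)$ by compact induction from explicit data.
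There is no assumption on the conductor or on the number of ramification jumps.
The case of Swan conductor one is the theorem of Henniart and Oi on simple supercuspidal representations.
\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a finite extension of $\Q_p$ with Weil group $W_F$, and let $n\geq1$.
The local Langlands correspondence of Arthur \cite{Art} divides the irreducible tempered representations of $\Sp_{2n}(F)$ into finite sets, the \textit{$L$-packets}, indexed by the tempered \textit{$L$-parameters}
\[
\phi\colon W_F\times\SL_2(\C)\rightarrow\SO_{2n+1}(\C).
\]
The packets are characterized by character identities, which do not tell us how to construct their members.

In this paper, we construct them when $\phi$ is an irreducible representation of $W_F$.
These are exactly the parameters whose packet consists of a single supercuspidal representation (\cite{Xu}).
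They exist only for $p=2$ (\cite{Pra}), and they were classified by Bushnell--Henniart \cite{BH11}.

Let us recall what is known about the corresponding representations.
For $n=1$, they are the restrictions of the exceptional representations of $\GL_2(F)$ studied by Kutzko \cite{Kut}.
For general $n$, Henniart--Oi \cite{HO} proved that the simple supercuspidal representations of Gross--Reeder \cite{GR} have irreducible parameters, namely those of Swan conductor $1$.
The case $F=\Q_2$ had been obtained by Henniart from the work of Adrian--Kaplan \cite{AK}, and orthogonal groups are treated in \cite{AHKO}.
Much more is known for odd $p$, where Stevens' construction \cite{Ste} is available (\cite{BHS18,BHS23,Tam}).
For $p=2$, there are the tame construction of Fintzen--Schwein \cite{FS} and the recently announced general constructions of inducing data \cite{T1,T2}.
To our knowledge, these works do not identify the representation having a prescribed irreducible parameter.

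We describe the irreducible parameters by \textit{data} $(K,\eta)$, where $K/F$ has degree $2n+1$ and $\eta\in K$ (Definition \ref{defn:datum}).
Up to an unramified twist, the parameter $\phi_\eta$ is induced from the Hilbert symbol $(1-\varpi\eta^2,\,\cdot\,)_K$, where $\varpi$ is a uniformizer of $F$.
The corresponding representation of $\GL_{2n+1}(F)$ is compactly induced from a quadratic character $\Lambda$.
From the minimal polynomial of $\eta$, we write down a symplectic space $W$ of dimension $2n$ and two compact sets $\mcC_0,\mcC_1$ of pairs of matrices $(X,Y)$, defined by congruences.
Each pair gives an element $h(X,Y)=1-XY^{-1}X^*$ of $\Sp(W)$.
Let $J_\eta\subset\Sp(W)$ be the stabilizer of $\mcC_0$ and $\mcC_1$, and let $H_\eta$ be the closed subgroup generated by $h(\mcC_0)h(\mcC_1)$.

\begin{thm}[Theorem \ref{thm:main} and Corollary \ref{cor:all}]\label{thm:intro}
Let $F$ be a finite extension of $\Q_2$ and $(K,\eta)$ a datum.
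\begin{enumerate}
\item
$H_\eta$ is an open normal subgroup of the compact open group $J_\eta$.
The rule
\[
h(X_0,Y_0)h(X_1,Y_1)\mapsto\Lambda(Y_0)\Lambda(Y_1)
\]
defines a character $\theta_\eta$ of $H_\eta$, and exactly one irreducible representation $\rho_\eta$ of $J_\eta$ contains $\theta_\eta$.
\item
The representation $\pi_\eta=\cInd_{J_\eta}^{\Sp(W)}\rho_\eta$ is irreducible and supercuspidal.
Its $L$-parameter is $\phi_\eta$, and its $L$-packet is a singleton.
\item
Every supercuspidal representation of $\Sp_{2n}(F)$ whose $L$-packet is a singleton is isomorphic to $\pi_\eta$ for a datum which is unique up to equivalence.
\end{enumerate}
\end{thm}

Here is how the proof goes.
As in \cite{HO}, we start from $\GL_{2n+1}$ and study the descended representation $\pi$.
However, we use an intertwining operator in place of character values.
Its kernel yields two distributions $T_0,T_1$ on $\Sp(W)$, obtained by pushing $\Lambda(Y)\,dX\,dY$ forward along $h$.
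They act on $\pi$ by a scalar, whose absolute value $\sfm$ can be read off from the Plancherel measure.

The main step is an exact stationary phase formula (Theorem \ref{thm:loc}).
It says that, in any convolution involving both $T_0$ and $T_1$, only disjoint translates of products of $\mcC_0$ and $\mcC_1$ contribute.
This decomposes $\pi$ into a direct sum indexed by $\Sp(W)/J_\eta$.
Finally, $\mcC_0$ and $\mcC_1$ turn out to have volume exactly $\sfm$.
Hence a certain average of unitary operators has a fixed vector, and this forces $\theta_\eta$ to be a well-defined character.

\begin{rem}
\begin{enumerate}
\item
We recover the irreducibility theorem of \cite{HO} in Corollary \ref{cor:ssc}.
The proof in \cite{HO} depends on the formal degree conjecture, now a theorem of Beuzart-Plessis \cite{BP}; ours does not use it.
\item
The character inducing $\phi_\eta$ need not be minimal (generic): its Howe factorization may have any length $d$.
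Data with $d>1$ occur already for $\Sp_8(\Q_2)$ (Remark \ref{rem:example}).
Most of the work in Section \ref{sec:loc} is caused by the interaction of the $d$ levels.
\item
The role of the map $h$ in residues of intertwining operators is due to Goldberg--Shahidi \cite{GS}.
For odd $p$, finite sums analogous to $T_0$ and $T_1$ appear as structure constants of Hecke algebras of covers in \cite{BHS23,Tam}.
There the type on the classical group is known in advance, whereas we use the sums to produce it.
\item
Reducible parameters are not treated here.
\end{enumerate}
\end{rem}

Section \ref{sec:constr} contains the constructions.
Section \ref{sec:loc} proves the stationary phase formula.
Section \ref{sec:lift} combines it with the local Langlands correspondence.

\medbreak
\noindent\textbf{Notations.}\quad
From now on $p=2$ and $N=2n+1$.
Let $\mcO$ be the ring of integers of $F$ and $q$ the order of its residue field.
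Let $v$ be the valuation of $\overline F$ with $v(\varpi)=1$, and let $\F$ be the residue field of $\overline F$.
We put $e=v(2)$, and fix a character $\psi$ of $F$ which is trivial on $\varpi\mcO$ but not on $\mcO$.

Norms on vector spaces are written additively and are all denoted by $\nu$.
Thus $\nu(\sum x_jf_j)=\min(v(x_j)+\nu(f_j))$ for some basis $(f_j)$.
They extend to duals, linear maps, and scalar extensions.
When a bound $\nu(x)\geq t$ is in force, the \textit{leading term} $\bar x$ is the class of $x$ modulo elements with $\nu>t$.
After rescaling over $\overline F$, we regard leading terms as vectors or maps over $\F$.
The rank of a map is at least that of its leading term.
If the leading term is surjective, then its right inverses and the elements of its kernel lift to the map itself.

We often use \textit{tame descent}.
If $\tK/F$ is a tame Galois extension, then $\tK$ has trace-dual bases $(\lambda_j)$, $(\lambda_j')$ with $v(\lambda_j\lambda'_j)=0$, and it has an integer of trace $1$.
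Suppose that norms are Galois-invariant.
By the formula $x=\sum\lambda'_j\Tr(\lambda_jx)$, leading terms of $F$-rational vectors span all leading terms.
By averaging, an $F$-rational system of linear equations and congruences which is solvable over $\tK$ is solvable over $F$.

\section{Construction of the inducing data}\label{sec:constr}

\subsection{Irreducible $L$-parameters}
Let $K/F$ be a field extension of degree $N$.
It is tame.
Let $\tK$ be its Galois closure and $\Gamma=v(\tK^\times)$.
The index $[\Gamma:\Z]$ is odd.
The letters $i,j$ denote $F$-embeddings $K\to\tK$, and we write $x_i=i(x)$.

\begin{defn}\label{defn:datum}
A \textit{datum} is a pair $(K,\eta)$ with $\eta\in K$ such that
\begin{itemize}
\item $v(\varpi\eta^2)>0$, and the norm of $a:=1-\varpi\eta^2$ is a square in $F$;
\item $s_{ij}:=e-\frac12-v(\eta_i-\eta_j)$ is positive for all $i\neq j$.
\end{itemize}
Two data are \textit{equivalent} if $v(\eta-\eta')>e-\frac12$ under some $F$-isomorphism $K\cong K'$.
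\end{defn}

For $i\ne j$, we have $0<s_{ij}<e$, $s_{ij}\in\frac12+\Gamma$, and $v(\eta_i+\eta_j)=v(\eta_i-\eta_j)$.
The character $\xi=(a,\,\cdot\,)_K$ is trivial on $F^\times$.
We put
\[
\phi_\eta=\Ind_{W_K}^{W_F}\xi\otimes\det\bigl(\Ind_{W_K}^{W_F}\xi\bigr).
\]
We will use both signs in the identity
\begin{equation}\label{eq:aa}
a_ia_j=(1\pm\varpi\eta_i\eta_j)^2-\varpi(\eta_i\pm\eta_j)^2.
\end{equation}
Let $x$ have odd normalized valuation in a finite extension of $F$.
Recall that $1-x$ is a square if $v(x)>2e$, and that $(1-x,\,\cdot\,)$ has depth $2e-v(x)$, measured by $v$, if $0<v(x)<2e$.
Hence $(a_ia_j,\,\cdot\,)_{\tK}$ has depth $2s_{ij}$.

\begin{prop}\label{prop:param}
The map $(K,\eta)\mapsto\phi_\eta$ is a bijection from the equivalence classes of data to the isomorphism classes of irreducible representations $W_F\to\SO_N(\C)$.
\end{prop}

\begin{proof}
This reformulates the classification of \cite{BH11}; we include the argument.
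The conjugates of $\xi$ are distinct on the wild inertia group $P_F$, so $\phi_\eta$ is irreducible.
It is orthogonal with trivial determinant.

Conversely, let $\phi$ be irreducible.
As $P_F$ is a pro-$2$ group, $\phi|_{P_F}$ is a sum of conjugate characters.
The number of distinct ones is odd, so one of them is self-dual.
Let $W_K$ be its stabilizer.
Then $\phi=\Ind\tau$, where $\tau$ is self-dual of odd dimension.
The representation $\tau\otimes\det\tau$ is tame.
The same argument for the tame inertia group, which has no nontrivial quadratic character, shows that it is unramified.
Hence $\tau$ is a quadratic character.

Put $\xi=\tau\cdot(\tau|_{F^\times}\circ\Nm_{K/F})=(a,\,\cdot\,)_K$.
This is trivial on $F^\times$.
So $\Nm_{K/F}(a)$ is a square, $a$ has even normalized valuation, and $a$ is a norm from $K(\sqrt\varpi)$.
Thus $a=1-\varpi\eta^2$ with $v(\varpi\eta^2)>0$, up to a square.
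The conjugates of $\xi$ are distinct on $P_F$, so $s_{ij}>0$ by \eqref{eq:aa}.
Comparing determinants gives $\phi\cong\phi_\eta$.
Finally, $\phi$ determines $(K,\xi)$ up to isomorphism, and \eqref{eq:aa} shows that $aa'$ is a square exactly when $v(\eta-\eta')>e-\frac12$.
\end{proof}

We now fix a datum.
Put $s_{ii}=0$, and let $0=s_0<s_1<\dots<s_d$ be the values of the $s_{ij}$.
The condition $s_{ij}\leq s_l$ is a Galois-stable equivalence relation.
We call its classes the \textit{clusters of level $l$}.
They correspond to the embeddings of a subfield $K_l$, and $K=K_0\supset\dots\supset K_d=F$.
For a cluster $c$ of level $l$, we put $s_c=s_l$.
If $l>0$, then $c$ is the union of an odd number $2n_c+1$ of clusters of level $l-1$, its \textit{children}.
For clusters $r,r'$, we put $s_{rr'}=s_c$, where $c$ is the smallest cluster containing both.

\begin{rem}\label{rem:example}
Take $F=\Q_2$, $\varpi=2$, $K=F(y)$ with $y^9=2$, and $\eta=y^{-3}+y$.
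The $s_{ij}$ with $i\neq j$ take the two values $7/18$ and $5/6$.
Replacing $a$ by $a\Nm_{K/F}(a)$ does not change them, and gives a datum with $d=2$.
\end{rem}

\subsection{The case of $\GL_{2n+1}$}
For $1\leq l\leq d$, define a quadratic character of $K_{l-1}^\times$ by
\[
\xi_l=\xi|_{K_{l-1}^\times}\cdot\bigl(\xi|_{K_l^\times}\circ\Nm_{K_{l-1}/K_l}\bigr).
\]
Then $\xi=\prod_l\xi_l\circ\Nm_{K/K_{l-1}}$.
Over $\tK$, the conjugates of $\xi|_{K_l^\times}$ are the symbols of $\prod_{i\in c}a_i$, for the clusters $c$ of level $l$.
Since clusters have odd size, $\xi_l$ has depth $2s_l$, and so does the product of any two of its $K_l$-conjugates under distinct embeddings.
Choose $\beta_l\in K_{l-1}$ with
\[
\xi_l(1+x)=\psi(\Tr_{K_{l-1}/F}\beta_lx)\qquad(v(x)>s_l).
\]
Then $v(\beta_l)=v(\beta_{l,\alpha}\pm\beta_{l,\alpha'})=-2s_l$ for distinct children $\alpha,\alpha'$ of a cluster of level $l$.

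For $\eps=(\eps_1,\dots,\eps_k)\in\{0,1\}^k$, let $M=M_\eps$ be $K^k$ with the norm
\[
\nu(m)=\min_p\bigl(v(m_p)+\eps_p/2\bigr).
\]
The trace pairing identifies the $F$-dual $M^\vee$ with $K^k$.
We give it the dual norm.
An $F$-bilinear form $Y$ on $M$ is viewed as the map $m'\mapsto Y(\cdot,m')$ from $M$ to $M^\vee$.

We have $M\otimes_F\tK=\bigoplus_iM_i$, and we put $M_c=\bigoplus_{i\in c}M_i$.
An $F$-linear map $x$ with source and target among $M,M^\vee$ has blocks $x_{ij}$.
Its $K_l$-linear part $\pr_lx$ is obtained by deleting the blocks with $s_{ij}>s_l$.
In each of these spaces of maps, we put
\[
\mfJ=\{x\mid\nu(x_{ij})\geq s_{ij}\text{ for all }i,j\},\qquad
\mfH=\{x\mid\nu(x_{ij})>s_{ij}\text{ for all }i,j\}.
\]
Then $\mfJ\mfJ\subset\mfJ$ and $\mfJ\mfH+\mfH\mfJ\subset\mfH$.
Let $\mfJ^\times$ be the set of $x\in\mfJ$ having an inverse in $\mfJ$.
For such $x$, put
\[
\Lambda(x)=\prod_{l=1}^d\xi_l\bigl(\det\nolimits_{K_{l-1}}\pr_{l-1}x\bigr)\in\{\pm1\}.
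\]
We have $\Lambda(x^t)=\Lambda(x)$.
If $x$ or $y$ lies in $1+\mfH$, then $\pr_{l-1}(xy)-\pr_{l-1}(x)\pr_{l-1}(y)$ has $\nu>2s_l$, so $\Lambda(xy)=\Lambda(x)\Lambda(y)$.

In $\End_F(K)$, we write $\bfJ^0$ for $\mfJ^\times$.
Since $s_{ij}\notin\Gamma$ for $i\ne j$, we have $\bfJ^0=\mcO_K^\times(1+\mfH)$.
So the same formula defines a character $\Lambda$ of $\bfJ=K^\times\bfJ^0$ extending $\xi$.

\begin{prop}\label{prop:GL}
\begin{enumerate}
\item
The representation $\Pi_\eta=\cInd_{\bfJ}^{\GL_F(K)}\Lambda$ is irreducible supercuspidal, with $L$-parameter $\phi_\eta$.
\item
Call an invertible form $Y$ on $M$ \textit{intertwining} if $\Lambda(x)\Lambda(x')=1$ for all $x,x'\in1+\mfH$ with $x^tYx'=Y$.
This holds if and only if $Y=yY'y'$, where $Y'$ is $K$-linear and $y,y'\in\mfJ$ satisfy $\nu(y-1)>0$ and $\nu(y'-1)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
The element $\beta_1+\dots+\beta_d$ and the lattice chain of $M$ define a simple stratum.
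Its group $H^1$ is $1+\mfH$, its group $J^1$ is $\{y\in\mfJ\mid\nu(y-1)>0\}$, and $\Lambda|_{H^1}$ is a simple character.
By \cite[Theorem 3.3.2]{BK}, the intertwining of this character is $J^1\GL_K(M)J^1$.
Applied to $\diag(\varpi^{-\eps_p})Y$, this gives (2).

The representation in (1) is Howe's representation \cite{How} for the admissible pair $(K/F,\xi)$.
By \cite{BH05}, its parameter is $\Ind(\xi\chi)$ for some tame character $\chi$.
It is self-dual, so $\chi^2=1$ and $\chi$ is unramified.
Its determinant is trivial because $\xi|_{F^\times}=1$.
These conditions single out $\phi_\eta$.
\end{proof}

\subsection{The case of $\Sp_{2n}$}
Write the minimal polynomial of $\eta$ as $TA(T^2)-B(T^2)$, with $A$ monic of degree $n$.
As $\eta_i+\eta_j\neq0$ for all $i,j$, we have $A(\eta^2)\neq0$ and $(B/A)(\eta^2)=\eta$.
Put $U=F[x]/(A)$ and $W=U\oplus U$, and define
\[
b(f,f')=-2\sum_{A(x)=0}\operatorname{Res}\frac{B}{A}f_0f'_1\,dx,\qquad
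\lan f,f'\ran=b(f,f')-b(f',f)
\]
for $f=(f_0,f_1)$ and $f'=(f'_0,f'_1)$.
Let $R=M_{(0,1)}=K^2$, and define $w\colon R\to W$ by
\[
w(u_0,u_1)=\Bigl(\Tr_{K/F}\frac{au_0}{x-\eta^2},\ \Tr_{K/F}\frac{au_1}{x-\eta^2}\Bigr).
\]
The Gram matrix of $w$ is essentially the Loewner matrix of $B/A$.
Indeed, for $u\in R_i$ and $u'\in R_j$ with $i\neq j$, the residue theorem gives
\begin{equation}\label{eq:C}
\lan wu,wu'\ran=C_{ij}\det(u,u'),\qquad C_{ij}=\frac{2a_ia_j}{\eta_i+\eta_j}.
\end{equation}

\begin{lem}\label{lem:model}
There is a Galois-stable decomposition $W\otimes\tK=\bigoplus_cW_c$ over the clusters of positive level, orthogonal for $b$, with $\dim W_c=2n_c$.
There is a Galois-invariant norm, the direct sum of norms on the $W_c$, with the following properties.
\begin{enumerate}
\item
It is self-dual for $\lan\,,\ran$, we have $\nu(b)\geq0$, and its values on $W_c$ lie in $s_c/2+\frac12\Gamma$.
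\item
The block $w_{ci}\colon R_i\to W_c$ has $\nu\geq2s_{ci}-3s_c/2$.
For $i\in c$, this bound is $s_c/2$.
\item
For $i\in c$, the leading term of $w_{ci}$ depends only on the child $\alpha$ containing $i$.
It has the form
\[
\bar w_\alpha\colon\F^2\to(\F[x']/\bar A_c)^2,\qquad u\mapsto u/(x'-\tau_\alpha^2),
\]
where $\deg\bar A_c=n_c$ and the $\tau_\alpha\in\F$ are distinct.
After rescaling, $\lan\bar w_\alpha u,\bar w_{\alpha'}u'\ran=\det(u,u')/(\tau_\alpha+\tau_{\alpha'})$ for $\alpha\neq\alpha'$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $c$, an element $j\in c$, and $\lambda\in\tK$ with $v(\lambda)=e-\frac12-s_c$.
Put $T=\eta_j+\lambda\tau$ and $x=\eta_j^2+\lambda^2x'$.
The relation $x=T^2$ becomes $x'=\tau^2+(2\eta_j/\lambda)\tau$, and $v(2\eta_j/\lambda)>0$.
Divide the minimal polynomial by a constant $\kappa$ so that it becomes primitive in $\tau$.
The result is $\tau\tilde A(x')-\tilde B(x')$, where $\tilde A=\lambda A/\kappa$ and $\tilde B=(B-\eta_jA)/\kappa$ are integral.
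Its reduction is a constant times $\prod_\alpha(\tau-\tau_\alpha)^{|\alpha|}$.

All the exponents $|\alpha|$ are odd.
Differentiating in characteristic $2$, we find that $\tilde A(\tau^2)$ reduces to a constant times
\[
\bar A_c(\tau^2)\prod_\alpha(\tau-\tau_\alpha)^{|\alpha|-1},\qquad
\bar A_c(\tau^2):=\frac{d}{d\tau}\prod_\alpha(\tau-\tau_\alpha).
\]
The polynomial $\bar A_c$ has degree $n_c$ and vanishes at no $\tau_\alpha^2$.
Hence it is also prime to the reduction of $\tilde B$.
By Hensel's lemma, it lifts to a factor $A_c$ of $A$.
For a root $x$ of $A_c$, the valuation $v(x-\eta_i^2)$ is maximal exactly for $i\in c$.
So the $A_c$ are pairwise coprime.
As $\sum n_c=n$, we get $U\otimes\tK=\bigoplus U_c$ with $U_c=\tK[x]/(A_c)$.

Give $U_c$ the Gauss norm for the basis $1,x',\dots,x'^{n_c-1}$, increased by $s_c/2+2v(\lambda)$.
This is independent of the choices.
On $W_c=U_c\oplus U_c$, put $\nu(f_0,f_1)=\min(\nu(f_0),\nu(f_1)+\frac12)$.
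In this basis, the residue pairing on $U_c$ is $-2\lambda^3$ times the pairing defined by $(\tilde B/\tilde A)\,dx'$, which is unimodular.
Since $v(2\lambda^3)=2(s_c/2+2v(\lambda))+\frac12$, we get (1).

Finally, $x-\eta_i^2=\lambda^2(x'-x'_i)$.
Here $x'_i$ reduces to $\tau_\alpha^2$ if $i\in\alpha$, and $v(x'_i)=2(s_c-s_{ci})$ if $i\notin c$.
With \eqref{eq:C}, this gives (2) and (3).
\end{proof}

In particular $W$ is symplectic, and we put $G=\Sp(W)$.
For $X\colon M\to W$, define $X^*\colon W\to M^\vee$ by $(X^*f)(m)=\lan Xm,f\ran$.
A \textit{pair} on $M$ consists of a map $X\colon M\to W$ and an invertible form $Y$ with $Y-Y^t=X^*X$.
This equation says that
\[
S:=Y-X^tbX
\]
is symmetric.
Direct multiplication shows that $h(X,Y):=1-XY^{-1}X^*$ lies in $G$, and that
\begin{equation}\label{eq:h}
\begin{gathered}
h(X,Y)X=XY^{-1}Y^t,\qquad h(X,-Y^t)=h(X,Y)^{-1},\\
h(Xg,g^tYg)=h(X,Y)\qquad(g\in\GL_F(M)).
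\end{gathered}
\end{equation}
The group $G$ acts on pairs through $X$, and this conjugates $h$.

For $0\leq t\leq\infty$, put $t_r=\min(t,s_r/2)$ and
\[
\mfX^t=\{X\colon M\to W\mid\nu(X_{ri})\geq s_{ri}-s_r/2+t_r\text{ for all }r,i\},\qquad
\mfX^{t+}=\bigcup_{t'>t}\mfX^{t'}.
\]
Thus $\mfX^\infty$ is given by $\nu(X_{ri})\geq s_{ri}$.
The filtration has finitely many jumps, all lying in $\frac12\Gamma\cap[0,s_d/2)$.
If $X\in\mfX^0$, then $X^tbX$ lies in $\mfJ$ and has $\nu>0$.

Let $S\in\mfJ$ be symmetric, and let $y_1,\dots,y_k\in K$ be the diagonal entries of $\pr_0S$.
The residue field of $K$ is perfect and $\varpi$ has odd normalized valuation in $K$.
So we can solve
\[
y_p\equiv a(u_{0p}^2+\varpi u_{1p}^2)\pmod{2\varpi^{\eps_p}\mcO_K}.
\]
The matrix $(u_{\mu p})$ is a $K$-linear map $u=u(S)\colon M\to R$ with $\nu(u)\geq0$.
Modulo maps with $\nu\geq e/2$, it is unique and additive in $S$.
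As $s_d<e$, the map $wu\in\mfX^0$ is well defined modulo $\mfX^\infty$.

\begin{defn}\label{defn:C}
For $\eps\in\{0,1\}$, let $\mcC_\eps^t$ be the set of pairs on $M_{(\eps)}=K$ such that
\[
Y\in\varpi^\eps\bfJ^0,\qquad X\in\mfX^0,\qquad X-wu(S)\in\mfX^t.
\]
Define $\mcC^{t+}_\eps$ similarly, and put $\mcC_\eps=\mcC_\eps^\infty$.
Let $J_\eta$ be the stabilizer in $G$ of $\mcC_0$ and $\mcC_1$.
Let $H_\eta$ be the closed subgroup generated by $h(\mcC_0)h(\mcC_1)$.
\end{defn}

Concretely, one obtains all elements of $\mcC_\eps$ by choosing any symmetric $S\in\varpi^\eps\bfJ^0$, then any $X\in wu(S)+\mfX^\infty$, and putting $Y=S+X^tbX$.

\section{A stationary phase formula}\label{sec:loc}

On the pairs on $K$, we use the measure $|\det Y|^{-N}dX\,dS$.
Here $dX$ and $dS$ are self-dual for the pairings $\sum_i\lan X_i,X'_i\ran$ and $\sum_{i\leq j}S_{ij}S'_{ij}$, with respect to a character of conductor $\mcO$.
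This measure is invariant under $G$ and $\GL_F(K)$.
For $\eps\in\{0,1\}$ and a real number $L$, define compactly supported measures on $G$ by
\[
T_\eps^L=\int_{Y\in\varpi^\eps\bfJ^0,\ \nu(X)\geq-L}\Lambda(Y)\,[h(X,Y)],\qquad
E_\eps=\int_{\mcC_\eps}\Lambda(Y)\,[h(X,Y)].
\]
Here $[h]$ is the Dirac mass at $h$, and $\nu(X)$ refers to $M_{(\eps)}$.

\begin{thm}\label{thm:loc}
The group $J_\eta$ is compact and open.
The set $G_L=\{g\in G\mid\nu(gw)\geq-L\}/J_\eta$ is well defined and finite.
If both $0$ and $1$ occur among $\eps_1,\dots,\eps_k$, then
\[
T_{\eps_1}^L*\dots*T_{\eps_k}^L=\sum_{g\in G_L}g\,(E_{\eps_1}*\dots*E_{\eps_k})\,g^{-1}.
\]
\end{thm}

This section is devoted to the proof.
We fix such a sequence $\eps$ and put $M=M_\eps$.
A tuple of pairs $(X_p,Y_p)$ with $Y_p\in\varpi^{\eps_p}\bfJ^0$ is the same as a pair $(X,Y)$ on $M$ in which $Y$ is block upper triangular with such diagonal blocks.
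Namely, $X=(X_1,\dots,X_k)$, and the upper blocks of $Y$ are $X_p^*X_{p'}$.
We call these pairs \textit{triangular}.
They satisfy $h(X,Y)=\prod_ph(X_p,Y_p)$.
We write $\omega=Y-Y^t$, which has rank at most $2n$, and $\mcC^t=\prod_p\mcC^t_{\eps_p}$.

An open and closed set of triangular pairs is \textit{negligible} if, for every $L$, the integral of $\prod_p\Lambda(Y_p)\,[h(X,Y)]$ over its part with $\nu(X)\geq-L$ vanishes.

\subsection{Integral pairs}
We call a triangular pair \textit{integral} if $Y\in\mfJ^\times$.
Then $\Lambda(Y)=\prod\Lambda(Y_p)$.
All pairs in $\mcC^0$ are integral.

\begin{lem}\label{lem:integral}
The non-integral pairs form a negligible set.
For an integral pair, we have $\nu(Y-\diag(\pr_0Y_p))>0$, and hence $\nu(\omega)>0$.
\end{lem}

\begin{proof}
Suppose that $Y$ is intertwining.
By Proposition \ref{prop:GL} (2), its leading term is $K$-linear.
If some block $X_p^*X_{p'}$ with $p<p'$ had $\nu\leq0$, then one with minimal $\nu$ would have a nonzero $K$-linear leading term.
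It would have rank $N>2n$, which is impossible.
So $\nu(Y-\diag(\pr_0Y_p))>0$, and Proposition \ref{prop:GL} (2) gives $Y\in\mfJ^\times$.
Conversely, elements of $\mfJ^\times$ are intertwining.
It remains to discard the non-intertwining $Y$.

Let $H^+$ be the group of block upper unipotent elements of $1+\mfH$.
Consider the map $(g,X,Y)\mapsto(Xg,g^tYg)$, for $g\in H^+$ and triangular non-intertwining $(X,Y)$.
By the Iwahori decomposition of $1+\mfH$, it is a bijection onto the set of all pairs on $M$ whose form lies in a coset $(1+\mfH)^tY$, with $Y$ a non-intertwining triangular form with diagonal blocks in the $\varpi^{\eps_p}\bfJ^0$.
Its Jacobian is constant, being a product of powers of the $|\det Y_p|$.
So our integral is proportional to a sum of integrals against $[h]$ of the functions
\[
x^tY\mapsto\Lambda(x)\prod_p\Lambda(Y_p)\qquad(x\in1+\mfH),
\]
each supported on one coset.
The action of $1+\mfH$ on pairs preserves the measure, $h$, and $\nu(X)$.
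So we may average each function under this action.
Each value of the average is a multiple of the integral of $\Lambda(x)\Lambda(x')$ over the group $\{(x,x')\mid x^tYx'=Y\}$.
This integral vanishes.
\end{proof}

\subsection{A transformation and its phase}
Fix $l\geq1$, and put $s=s_l$ and $\beta=\beta_1+\dots+\beta_l$.
Let $\Xi\colon M^\vee\to M$ be alternating \textit{of level $l$}, that is, $\pr_l\Xi=\Xi$ and $\pr_{l-1}\Xi=0$.
We call $\Xi$ \textit{admissible} for an integral pair in either of the following cases:
\begin{enumerate}
\item[(A)] $\nu(\Xi)\geq s$;
\item[(B)] $X\in\mfX^0$, $\nu(\Xi)>s/2$, and $\nu(X\Xi)>s$.
\end{enumerate}
If $X\in\mfX^0$, then (A) implies (B).

Put $g_0=1+\Xi Y$.
Then
\[
g_0^tYg_0=(1-Y^t\Xi)(1+Y\Xi)Y=(1+\Delta)Y,\qquad\Delta=\omega\Xi-Y^t\Xi Y\Xi.
\]
In both cases, $\Delta$ lies in the ideal $\mfH_l=\{x\in\mfH\mid\nu(x)>s\}$.
So there is a unique block upper unipotent $g_1\in1+\mfH_l$ such that $g^tYg$ is triangular for $g=g_0g_1$.
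We call $(X,Y)\mapsto(Xg,g^tYg)$ the \textit{$\Xi$-move}.
It preserves $h$ and $\nu(X)$, and it multiplies $\Lambda(Y)$ by the \textit{phase}
\[
P(\Xi):=\Lambda(1+\Delta)\in\{\pm1\}.
\]

For fixed $\Xi$, the move is injective and preserves the measure.
Indeed, $g$ depends only on $Y$, and $\nu(g(Y)-g(Y'))>\nu(Y-Y')$.
So $Y\mapsto g^tYg$ is an isometry, and the move preserves $dX\,dY$ on the ambient space.
Moreover, it transforms the defining equation $Y-Y^t-X^*X$ by a unimodular linear map.
Consequently:
\begin{equation}\label{eq:cancel}
\parbox{0.85\textwidth}{An open and closed set which is stable under the $\Xi$-move, and on which $\Xi$ is admissible with $P(\Xi)=-1$, is negligible.}
\end{equation}

We record an estimate.
We have $v(\beta_i-\beta_j)\geq-2\min(s_{ij},s)$ for the conjugates of $\beta$.
Hence, for $X\in\mfX^0$ and any $j\in r$,
\begin{equation}\label{eq:beta}
\nu\bigl(X_{ri}(\beta_i-\beta_j)\bigr)\geq s_{ri}/2-2\min(s_{ri},s)\geq-3s/2.
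\end{equation}
In particular, $\nu(X\beta\Xi)>-s$ in case (B).

\begin{prop}\label{prop:phase}
Let $S=\diag(\pr_0Y_p)$ in case {\rm(A)}, and $S=Y-X^tbX$ in case {\rm(B)}.
Put $u=u(S)$ and $\omega^0=(wu)^*(wu)$.
Then
\[
P(\Xi)=\psi\bigl(\tr\beta(\omega-\omega^0)\Xi\bigr).
\]
\end{prop}

\begin{proof}
For $l'\leq l$, the $l'$-th factor of $\Lambda(1+\Delta)$ is $\psi(\tr\beta_{l'}\Delta)$.
For $l'>l$, put $Y'=\pr_{l'-1}Y$.
Then $\pr_{l'-1}(1+\Delta)$ is congruent to $(1-Y'^t\Xi)(1+Y'\Xi)$ modulo $\nu>2s_{l'}$.
These two factors have the same determinant, so the $l'$-th factor of $\Lambda$ is $1$.
Thus $P(\Xi)=\psi(\tr\beta\Delta)$.

We now compute modulo elements of positive valuation.
First, $\tr\beta Y^t\Xi Y\Xi\equiv\tr\beta S\Xi S\Xi$.
In case (A), this follows from $\nu(Y-S)>0$.
In case (B), it follows from $\nu(X\Xi)>s$ and $\nu(X\beta\Xi)>-s$.

Expand $\tr\beta S\Xi S\Xi$ in the standard basis of $\bigoplus M_i$, and pair each term with its transpose.
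We have $\nu((\beta_i+\beta_j)S_{ij})\geq-s$ for all $i,j$, because $e>s$.
So the paired terms cancel.
Only the terms with two diagonal entries of $S$ remain.
These have valuation $>-s$, so signs and multiples of $2$ can be ignored.
Put $Z=u\Xi u^t$, with entries $Z_{ij}^{\mu\mu'}$ for $\mu,\mu'\in\{0,1\}$.
The definition of $u$ gives
\[
\tr\beta S\Xi S\Xi\equiv\sum_{i,j}\beta_ia_ia_j\sum_{\mu,\mu'}\varpi^{\mu+\mu'}(Z_{ij}^{\mu\mu'})^2.
\]
With \eqref{eq:C}, we get $\tr\beta(\omega^0\Xi-S\Xi S\Xi)\equiv\sum_{\{i,j\}}(\beta_i+\beta_j)x_{ij}$.
The sum is over the unordered pairs with $s_{ij}=s$, and
\[
x_{ij}=\sum_{z=Z_{ij}^{01},\,Z_{ji}^{01}}(C_{ij}z-\varpi a_ia_jz^2)\ -\sum_{z=Z_{ij}^{00},\,\varpi Z_{ij}^{11}}a_ia_jz^2.
\]

It suffices to show that $\psi$ is trivial on the sum over each Galois orbit.
Let $F'\subset\tK$ be the fixed field of the stabilizer of $\{i,j\}$.
The character $(a_ia_j,\,\cdot\,)_{F'}$ is given by $1+x\mapsto\psi(\Tr_{F'/F}(\beta_i+\beta_j)x)$ for $v(x)>s$.
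Indeed, this holds over $\tK$ by the definition of $\beta$, and $\tK/F'$ is tame.
So we must show that $(a_ia_j,1+x_{ij})_{F'}=1$.

Each of the four summands $x$ of $x_{ij}$ has valuation $>s$.
So we may replace $1+x_{ij}$ by the product of the four elements $1+x$.
By \eqref{eq:aa},
\[
1+C_{ij}z-\varpi a_ia_jz^2=\Bigl(1+\frac{C_{ij}z}2\Bigr)^2-a_ia_j\Bigl(\frac{1+\varpi\eta_i\eta_j}{\eta_i+\eta_j}\,z\Bigr)^2.
\]
Hence all four elements have trivial symbol over $F''=i(K)j(K)$.
This finishes the proof if $F''=F'$.

Otherwise, $F''/F'$ is unramified quadratic.
The first two elements are conjugate, so their product has trivial symbol over $F'$.
In the other two, $z$ is anti-invariant.
So $z^2=z'^2u'$ with $z'\in F'$ and $u'\equiv1\pmod4$, and we may replace $z$ by $z'$.
\end{proof}

\subsection{Leading terms}
For an integral pair, the leading term $\bar u$ depends only on the leading terms of the $Y_p$.
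Each $\bar u_i\colon\bar M_i\to\F^2$ is surjective, because both $0$ and $1$ occur in $\eps$.
For a cluster $c$, put $\bar u_c=\sum_{i\in c}\bar u_i$.
If $c$ has positive level, put
\[
\bar X_c=\sum_\alpha\bar w_\alpha\bar u_\alpha\colon\bar M_c\to\bar W_c,
\]
the sum being over the children of $c$.
By Lemma \ref{lem:model}, the class $\bar X$ of $wu$ in $\mfX^0/\mfX^{0+}$ consists of the $\bar X_c$.
Its blocks with $i\notin c$ vanish.

\begin{lem}\label{lem:linear}
\begin{enumerate}
\item
The map $((\bar X_r)_{r\subset c},\bar u_c)\colon\bar M_c\to\bigoplus_{r\subset c}\bar W_r\oplus\F^2$ is surjective.
\item
For each child $\alpha$ of $c$, let $M'_\alpha\subset\bar M_\alpha$ be a subspace on which $\bar u_\alpha$ is surjective.
Let $\omega'$ be an alternating form on $M'=\bigoplus M'_\alpha$ which agrees with $\bar X_c^*\bar X_c$ between distinct summands.
If $\omega'$ has rank at most $2n_c$, then $\omega'=\bar X_c^*\bar X_c$.
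\item
Let $\delta\colon M'\to\bar W_c$ be such that $\delta^*\bar X_c+\bar X_c^*\delta$ vanishes between distinct summands.
Then $\delta=\gamma\bar X_c$ with $\gamma^*=-\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Any $n_c+1$ of the vectors $(1/(x'-\tau_\alpha^2),1)$ in $\F[x']/\bar A_c\oplus\F$ are independent.
Indeed, a relation gives a rational function whose numerator has degree $<n_c$ and is divisible by $\bar A_c$.
Now (1) follows by induction on the level.

For (2), let $\tau$ act on $M'_\alpha$ by $\tau_\alpha$.
Lemma \ref{lem:model} (3) gives
\[
\omega'(\tau m,m')+\omega'(m,\tau m')=\sum_{\alpha\neq\alpha'}\det(\bar u_\alpha m,\bar u_{\alpha'}m').
\]
The number of children is odd.
So the radical $M''$ of the right-hand side consists of the $m$ for which $\bar u_\alpha m$ is independent of $\alpha$.
It has codimension $4n_c$.
The kernel of $\omega'$ is isotropic for this form and has codimension at most $2n_c$.
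So it is maximal isotropic and contains $M''$.
The same holds for $\bar X_c^*\bar X_c$.
The difference of the two forms is block diagonal and kills $M''$, which projects onto every $M'_\alpha$.
Hence the difference is zero.

For (3), work over the dual numbers $\F[\epsilon]$.
The map $\bar X_c+\epsilon\delta$ is surjective, so the kernel of its Gram form is a direct summand of corank $2n_c$.
The argument for (2) applies and gives $\delta^*\bar X_c+\bar X_c^*\delta=0$.
This implies (3).
\end{proof}

\subsection{The first approximation}
For a real number $t$, put
\[
\mfk^t=\{\gamma\in\End(W)\mid\nu(\gamma_{rr'})\geq s_{rr'}-s_r/2-s_{r'}/2+t\},\qquad
\mcK=G\cap(1+\mfk^{0+}).
\]
We have $\mfk^t\mfk^{t'}\subset\mfk^{t+t'}$, and $\mfk^t\mfX^0\subset\mfX^t$ for $t\geq0$.
The compact open group $\mcK$ preserves the norm of $W$ and the set $\mcC^{0+}$.

An element $\gamma\in\mfk^t$ for which $\lan\cdot,\gamma\cdot\ran$ is alternating can be written as $x+x^*$ with $x\in\mfk^t$.
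By successive approximation, we get the following statement, also for each sum $W_{(l)}$ of the $W_c$ of level $l$.
\begin{equation}\label{eq:hensel}
\parbox{0.85\textwidth}{If $t>0$, $\gamma_0\in1+\mfk^t$, and $\lan\cdot,\gamma_0\cdot\ran$ is alternating, then $\gamma_0=\gamma^*\gamma$ for some $\gamma\in1+\mfk^t$.}
\end{equation}

\begin{prop}\label{prop:first}
The complement of $G\cdot\mcC^{0+}$ is negligible.
If $g\mcC^{0+}$ meets $\mcC^{0+}$, then $g\in\mcK$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:integral}, we need only consider integral pairs.
Consider the condition
\begin{equation}\label{eq:first}
\nu(\omega_{ij}-\omega^0_{ij})>s_{ij}\quad\text{for all }i\neq j.
\end{equation}
It holds on $G\cdot\mcC^{0+}$.
Both this condition and the phases in case (A) depend only on $Y$ modulo $\mfH$, and the moves preserve this class.
If \eqref{eq:first} fails at level $l$, then Proposition \ref{prop:phase} and tame descent give a $\Xi$ of type (A) with $P(\Xi)=-1$, since $v(\beta_i+\beta_j)=-2s_l$ for $s_{ij}=s_l$.
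By \eqref{eq:cancel}, such pairs are negligible.

Assume \eqref{eq:first}.
We construct $X'\in wu+\mfX^{0+}$ with $X'^*X'=\omega$.
As such an $X'$ is surjective, this gives $X\in GX'$, as required.
Suppose that the rows $X'_r$ of level $<l$ have been constructed, and that
\[
\omega_l:=\omega-\sum_{r\text{ of level}<l}X_r'^*X'_r
\]
has rank less than $[K_{l-1}:F]$.
This is true for $l=1$.

For $s_{ij}\geq s_l$, the subtracted terms contribute $\nu>s_{ij}$ to the $(i,j)$ block.
If $\nu(\omega_l)<s_l$, the leading term of $\omega_l$ would therefore be $K_{l-1}$-linear and nonzero, contradicting the rank bound.
So $\nu(\omega_l)\geq s_l$, and the leading term is $K_l$-linear.
Its blocks at the clusters $c$ of level $l$ all have the same rank, which is thus at most $2n_c$.
By Lemma \ref{lem:linear} (2), they equal $\bar X_c^*\bar X_c$.

By Lemma \ref{lem:linear} (1), there is an $F$-rational map $\sigma=\bigoplus\sigma_c\colon W_{(l)}\to M$, with $\sigma_c\colon W_c\to M_c$, such that
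\[
\nu(\sigma)\geq-s_l/2,\qquad\bar X_c\bar\sigma_c=1,\qquad\bar u_c\bar\sigma_c=0.
\]
Define $X''\colon M\to W_{(l)}$ by $\lan f,X''m\ran=\omega_l(\sigma f,m)$.
On $M_c$, the row $X''_c$ has leading term $\bar X_c$.
For $j\notin c$, the leading term of $\omega_l$ on $M_c\times M_j$ factors through $\bar u_c$, so $\nu(X''_{cj})>s_{cj}-s_l/2$.
Thus $X''$ is congruent modulo $\mfX^{0+}$ to the rows of $wu$ of level $l$, and $X''\sigma\in1+\mfk^{0+}$.

Write $X''\sigma=\gamma^*\gamma$ by \eqref{eq:hensel}, and take $(\gamma^*)^{-1}X''$ for the rows of $X'$ of level $l$.
Then $\omega_{l+1}$ is the Schur complement of $\sigma W_{(l)}$ in $\omega_l$.
So the rank drops by $\dim W_{(l)}=[K_{l-1}:F]-[K_l:F]$.
At the end, $\omega_{d+1}=0$.
This proves the first assertion.

Now let $(X,Y)$ and $(gX,Y)$ lie in $\mcC^{0+}$, and put $y=g-1$.
Then $yX\in\mfX^{0+}$.
By Lemma \ref{lem:linear} (1), we can choose $\sigma_r\colon W_r\to M_r$ for all $r$, such that
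\[
\nu(\sigma_r)\geq-s_r/2,\quad X_r\sigma_r=1,\quad X_{r'}\sigma_r=0\ \ (r'\subsetneq r),\quad\bar u_r\bar\sigma_r=0.
\]
Their sum $\sigma$ satisfies $X\sigma-1\in\mfk^{0+}$.
Suppose that $y\in\mfk^t\smallsetminus\mfk^{t+}$ with $t\leq0$.
The equality $y=yX\sigma-y(X\sigma-1)$ shows that $y_{r'r}$ satisfies the bound of $\mfk^{t+}$ unless $r'\subsetneq r$.
By symmetry, the same holds for $g^{-1}-1=y^*$.
Hence $y\in\mfk^{t+}$, a contradiction.
\end{proof}

\subsection{Higher approximations}
Fix $t$ with $0<t<s_d/2$.
Call a cluster $r$ of positive level \textit{active} if $s_r>2t$, and \textit{inactive} otherwise.
For a pair in $\mcC^t$, put $\delta=X-wu$.
Its class $\bar\delta\in\mfX^t/\mfX^{t+}$ has only active rows.
Let $\alpha\neq\alpha'$ be children of an active cluster $c$.
For $m\in\bar M_\alpha$ and $m'\in\bar M_{\alpha'}$, put
\begin{multline*}
D_{\alpha\alpha'}(m,m')=\lan\bar\delta_cm,\bar X_cm'\ran+\lan\bar X_cm,\bar\delta_cm'\ran\\
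+\sum_{r\subset\alpha\text{ active}}\lan\bar X_rm,\bar\delta_rm'\ran
+\sum_{r\subset\alpha'\text{ active}}\lan\bar\delta_rm,\bar X_rm'\ran.
\end{multline*}

\begin{lem}\label{lem:linearized}
Let $\Xi$ be admissible of level $l$, with $s=s_l>2t$ and $\nu(\Xi)\geq s-t$.
Then
\[
P(\Xi)=\psi\Bigl(\sum_{\{\alpha,\alpha'\}}(\bar\beta_{l,\alpha}+\bar\beta_{l,\alpha'})\tr(D_{\alpha\alpha'}\bar\Xi_{\alpha'\alpha})\Bigr).
\]
The sum is over the pairs of distinct children of the clusters of level $l$.
\end{lem}

\begin{proof}
We use Proposition \ref{prop:phase}.
The row $r$ contributes $X_{r\alpha}^*\delta_{r\alpha'}+\delta_{r\alpha}^*(wu)_{r\alpha'}$ to the $(\alpha,\alpha')$ block of $\omega-\omega^0$.
Terms with $\nu>s+t$ do not affect the phase.
For terms with $\nu\geq s+t$, we may replace $\beta$ by $\beta_l$.

The row $c$ gives the first two terms of $D_{\alpha\alpha'}$.
Suppose that $r\neq c$ is contained in neither $\alpha$ nor $\alpha'$.
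Then $s':=s_{r\alpha}=s_{r\alpha'}\geq s$, and the contribution has $\nu\geq2s'-s_r+t_r>s+t$.

By symmetry, it remains to treat $r\subset\alpha$.
By Lemma \ref{lem:model} (2), the term $\delta_{r\alpha}^*(wu)_{r\alpha'}$ has $\nu\geq2s-s_r+t_r>s+t$.
If $r$ is active, then $X_{r\alpha}^*\delta_{r\alpha'}$ gives the corresponding term of $D_{\alpha\alpha'}$.

Let $r$ be inactive, so that $\nu(\delta_{r\alpha'})\geq s$.
For the children $\alpha''\neq\alpha$ of $c$, we have $\nu(X_{r\alpha''}\Xi_{\alpha''\alpha'})>s$.
So $\nu(X\Xi)>s$ gives $\nu(X_{r\alpha}\Xi_{\alpha\alpha'})>s$.
By \eqref{eq:beta}, we also get $\nu(X_{r\alpha}\beta\Xi_{\alpha\alpha'})>-s$.
Hence this row does not affect the phase.
\end{proof}

Let $\bar M_\alpha^t\subset\bar M_\alpha$ be the common kernel of the $\bar X_r$ for the inactive $r\subset\alpha$.
Let $\mathfrak g_t$ be the space of $\gamma\in\mfk^t/\mfk^{t+}$ such that $\gamma^*=-\gamma$, and $\gamma_{rr'}=0$ when $r$ and $r'$ are both inactive.

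\begin{lem}\label{lem:exact}
The map $\gamma\mapsto\gamma\bar X$ from $\mathfrak g_t$ to $\mfX^t/\mfX^{t+}$ is injective.
Its image consists of the $\bar\delta$ for which every $D_{\alpha\alpha'}$ vanishes on $\bar M^t_\alpha\times\bar M^t_{\alpha'}$.
\end{lem}

\begin{proof}
By tame descent, we may extend scalars.
Comparing the bounds defining $\mfk^t$ and $\mfX^t$, we find that $\bar\delta=\gamma\bar X$ means
\begin{align*}
\bar\delta_c&=\sum_{r\subset c}\gamma_{cr}\bar X_r&&\text{on }\bar M_c\quad(c\text{ active}),\\
\bar\delta_r&=\gamma_{rc}\bar X_c+\sum_{r'\subset\alpha'}\gamma_{rr'}\bar X_{r'}&&\text{on }\bar M_{\alpha'}\quad(r\subset\alpha\text{ active}).
\end{align*}
Injectivity follows from Lemma \ref{lem:linear} (1).
Substituting these formulas and using $\gamma^*=-\gamma$ shows that $D_{\alpha\alpha'}$ vanishes on $\bar M^t_\alpha\times\bar M^t_{\alpha'}$.

Conversely, assume this vanishing.
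Let $M'_\alpha$ be the common kernel of all $\bar X_r$ with $r\subset\alpha$.
For active $c$, Lemma \ref{lem:linear} (3) gives $\bar\delta_c=\gamma_{cc}\bar X_c$ on $\bigoplus M'_\alpha$.
So $\bar\delta_c-\gamma_{cc}\bar X_c=\sum_{r\subsetneq c}\gamma_{cr}\bar X_r$ on $\bar M_c$, for suitable $\gamma_{cr}$.
Put $\gamma_{rc}=-\gamma_{cr}^*$ and subtract $\gamma\bar X$.
We may thus assume that $\bar\delta_c=0$ on $\bar M_c$ for all active $c$.

Now take $m'\in M'_{\alpha'}$ and let $m$ vary in $\bar M^t_\alpha$.
This shows that $\bar\delta_r$ kills $M'_{\alpha'}$ for active $r\subset\alpha$.
So $\bar\delta_r=\sum_{r'\subset\alpha'}\gamma_{rr'}\bar X_{r'}$ on $\bar M_{\alpha'}$.
The vanishing of $D_{\alpha\alpha'}$ then says that $\gamma_{r'r}=-\gamma_{rr'}^*$ when $r'$ is also active.
When $r'$ is inactive, we define $\gamma_{r'r}$ by this equation.
\end{proof}

We call a pair in $\mcC^{0+}$ \textit{critical} if $P(\Xi)=1$ for every admissible $\Xi$.
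This property is invariant under $\mcK$.
Every pair in $\mcC^\infty$ is critical, by Lemma \ref{lem:linearized} with $t$ close to $s/2$.

\begin{prop}\label{prop:higher}
There is a finite set $\mcG_t\subset\mcK$, independent of $\eps$, such that the sets $g\mcC^{t+}$ for $g\in\mcG_t$ are disjoint subsets of $\mcC^t$.
The complement of their union in $\mcC^t$ is negligible and contains no critical pair.
\end{prop}

\begin{proof}
Lift each element of $\mathfrak g_t$ to some $\gamma\in\mfk^t$ with $\gamma^*=-\gamma$ and with the same vanishing blocks.
By \eqref{eq:hensel}, we can choose $g\in G$ with $g\equiv1+\gamma$ modulo $\mfk^{2t}$.
Let $\mcG_t$ be the set of these elements.
Replacing $X$ by $gX$ changes $S$ by a form with $\nu>2t$, since the block $\gamma_{rr'}$ contributes $\nu\geq s_{rr'}+t$.
So $u$ changes by a map with $\nu>t$.
Hence $g$ preserves $\mcC^t$ and adds $\gamma\bar X$ to $\bar\delta$.
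By Lemma \ref{lem:exact}, the sets $g\mcC^{t+}$ are disjoint.
The complement of their union is the set where some $D_{\alpha\alpha'}$ is nonzero on $\bar M^t_\alpha\times\bar M^t_{\alpha'}$.

Partition this complement according to $(\bar u,\bar\delta)$.
For each part, choose a level $l$ at which such a $D_{\alpha\alpha'}$ occurs, and put $s=s_l$.
Subdivide the part according to $X$ modulo $\nu>s$.
Let $\mcZ$ be one of the resulting pieces, and pick a pair in it.

By Lemma \ref{lem:linear} (1), $\bar M_\alpha^t$ consists of the leading terms of the common kernel of the $X_{r\alpha}$ for inactive $r\subset\alpha$.
Consider the $\Xi$ of level $l$ with $\nu(\Xi)\geq s-t$ whose blocks lie in the tensor products of these kernels.
They satisfy $\nu(X\Xi)>s$.
Indeed, the blocks $X_{r\alpha}$ with $r\subset\alpha$ inactive contribute zero, and all other blocks of $X$ involved have $\nu>t$.
So these $\Xi$ are admissible on all of $\mcZ$.
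By Lemma \ref{lem:linearized} and tame descent, one of them has $P(\Xi)=-1$ on $\mcZ$.

By \eqref{eq:cancel}, it remains to check that the $\Xi$-move preserves $\mcZ$.
Let $g\in\GL_F(M)$ be the element defining the move, so that $g-1\in\Xi Y+\mfH_l$.
Then $\nu(X(g-1))>s$.
Moreover $\nu(g-1)\geq s-t$, and $\nu((g-1)_{ji})\geq s_{ij}$ when $s_{ij}>s$.
Hence, when $s_{ri}>s$, the $(r,i)$ block of $X(g-1)$ has
\[
\nu\geq s_{ri}-s_r/2+\min(s-t,s_r).
\]
Thus $X(g-1)\in\mfX^{t+}$.
Finally, $S$ changes by a form with $\nu>s$, so $u$ changes by a map with $\nu>s/2>t$.
Therefore $\bar u$ and $\bar\delta$ are unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
The group $J_\eta$ is open because $\mcC_0$ and $\mcC_1$ are compact open.
It lies in $\mcK$ by Proposition \ref{prop:first}.

Apply Proposition \ref{prop:first}, and then Proposition \ref{prop:higher} at each positive jump of the filtration $\mfX^t$.
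We obtain a set $\mcG\subset G$, independent of $\eps$, such that the sets $g\mcC^\infty$ for $g\in\mcG$ are disjoint.
The complement of their union is negligible.
Since criticality is $\mcK$-invariant, this union contains every $G$-translate of every pair in $\mcC^\infty$.

We claim that $\mcG$ is a set of representatives of $G/J_\eta$.
Its elements lie in distinct cosets, by disjointness.
Let $g\in G$, and fix $(x_0,x_1)\in g(\mcC_0\times\mcC_1)$.
It lies in $g'(\mcC_0\times\mcC_1)$ for a unique $g'\in\mcG$.
For any $x\in g\mcC_\eps$, the triple $(x_0,x_1,x)$ lies in a translate of $\mcC_0\times\mcC_1\times\mcC_\eps$ by an element of $\mcG$.
That element must be $g'$.
So $g\mcC_\eps\subset g'\mcC_\eps$ for $\eps=0,1$.
These compact open sets have the same volume, so they are equal, and $g\in g'J_\eta$.

Finally, by Lemma \ref{lem:linear} (1), the map $w$ and every $X$ occurring in $\mcC^{0+}$ induce the same quotient norm on $W$, namely $\nu-s_r/2$ on $W_r$.
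Hence $\nu(gX)=\nu(gw)$.
The condition $\nu(gX)\geq-L$ therefore selects the cosets in $G_L$, and they form a bounded set.
\end{proof}

\section{Endoscopic lifting}\label{sec:lift}

\subsection{Local Langlands correspondence for $\Sp_{2n}$}
We write $\phi=\phi_\eta$ and $\Pi=\Pi_\eta$.
As $\phi$ is irreducible, its $L$-packet consists of one representation $\pi$, and $\pi$ is supercuspidal (\cite[Theorem 1.5.1]{Art}, \cite{Xu}).

Let $\sigma$ be an irreducible supercuspidal representation of $G$ with $L$-parameter $\phi_\sigma$.
Regard $\GL_F(K)\times G$ as a Levi subgroup of $\Sp(K^\vee\oplus W\oplus K)$.
The unipotent radical of the standard parabolic subgroup consists of the matrices
\[
n(X,Y)=\begin{pmatrix}1&X^*&Y\\&1&X\\&&1\end{pmatrix},\qquad Y-Y^t=X^*X.
\]
Let $I(\lambda)$ be the normalized induction of $\Pi|\det|^\lambda\otimes\sigma$.
Let $\mathcal M(\lambda)\colon I(\lambda)\to I(-\lambda)$ be the standard intertwining operator.
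We define it using the measure $dX\,dS$, the Weyl element $\dot w$ given by the trace form, and the self-duality $f\mapsto f({}^t(\cdot)^{-1})$ of $\Pi$.
The idempotents of $K\otimes\tK$ are orthonormal for the trace form.
So this is the usual normalization of measures, by a Chevalley basis and a character of conductor $\mcO$.
The Plancherel measure $\mu$ is defined by $\mathcal M(-\lambda)\mathcal M(\lambda)=\mu(\lambda)^{-1}$.

We use the following known results.
\begin{itemize}
\item
(Harish-Chandra; see \cite[Section 5.4]{Sil}.)
The operator $\mathcal M(\lambda)$ is rational in $q^{-\lambda}$.
Its poles are simple and occur only at zeros of $\mu$ on the imaginary axis.
If $\mu(0)=0$, then $I(0)$ is irreducible.
\item
(\cite[Proposition 2.3.1]{Art}; see \cite[Appendix B]{GI} for the measures.)
For imaginary $\lambda$ and a character of conductor $\mcO$, we have
\[
|\mu(\lambda)|=|\gamma(\lambda,\phi\otimes\phi_\sigma)\,\gamma(2\lambda,\wedge^2\phi)|^2.
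\]
\end{itemize}

\subsection{A consequence of the Plancherel measure formula}
Let $f$ be the residue degree of $K/F$.
We put
\[
Q=q^{\sum_{i<j}(s_{ij}+1/2)},\qquad\sfm=(1-q^{-f})\,q^{-(N-f)/2}\,Q^{-3}.
\]
The involution $(X,Y)\mapsto(X,-Y^t)$ preserves $\Lambda(Y)$, the measure, and $\mcC_\eps$.
By \eqref{eq:h}, the measures $T_\eps^L$ and $E_\eps$ are therefore self-adjoint.

\begin{prop}\label{prop:scalar}
There is a real number $c(\sigma)$ such that, for $\eps\in\{0,1\}$ and every vector $x$ of $\sigma$,
\[
\sigma(T^L_\eps)x=c(\sigma)x\quad\text{for all large }L.
\]
We have $c(\pi)=\pm\sfm$, and $c(\sigma)=0$ if $\sigma\not\cong\pi$.
\end{prop}

\begin{proof}
Put $z=q^{-f\lambda}$.
The representation $\wedge^2\phi$ has no $P_F$-invariants, and its Artin conductor is $\sum_{i<j}(1+2s_{ij})$.
So its $\gamma$-factor has absolute value $Q$ on the imaginary axis.
The factor $L(\lambda,\phi\otimes\phi_\sigma)$ is $1$ unless $\phi_\sigma$ is an unramified twist of $\phi$.
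In that case, self-duality and the determinant force $\phi_\sigma\cong\phi$.
Thus $\mathcal M$ is holomorphic if $\sigma\not\cong\pi$.

For $\sigma=\pi$, we have $L(\lambda,\phi\otimes\phi)=(1-z)^{-1}$.
The Artin conductor of $\phi\otimes\phi$ is $N-f+\sum_{i\neq j}(1+2s_{ij})$.
Hence $|\mu(\lambda)|\sim|1-z|^2\sfm^{-2}$ as $\lambda\to0$, and the poles of $\mathcal M$ lie over $z=1$.
In all cases, $(1-z)\mathcal M(\lambda)$ tends to a scalar $c(\sigma)$ as $\lambda\to0$.
We have $|c(\pi)|=\sfm$, and $c(\sigma)=0$ otherwise.

For invertible $Y$, the element $\dot w^{-1}n(X,Y)$ is the product of an element of the parabolic subgroup with Levi component $({}^tY^{-1},h(X,Y))$ and a lower unipotent matrix with bottom row $(Y^{-1},Y^{-1}X^*,1)$.
Let $f_0\in\Pi$ be a unit vector supported on $\bfJ$.
Its matrix coefficient is $\Lambda$, extended by zero.

Take the section of $I(\lambda)$ supported in the big cell which equals $f_0\otimes x$ on the lower unipotent matrices whose bottom row $(Y',X',1)$ satisfies $\nu(Y')\geq0$ and $\nu(X')\geq-L_0$, and which vanishes on the others.
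Apply $\mathcal M(\lambda)$, evaluate at $1$, and pair with $f_0\otimes x'$.
We split the integral according to $Y\in\varpi_K^{-j}\bfJ^0$, where $\varpi_K$ is a uniformizer of $K$.
Acting on pairs by an element of $K^\times$, we move this coset to $\varpi^\eps\bfJ^0$, where $\eps\equiv j\pmod2$.
The result is
\[
\sum_{j\geq0}z^j\bigl(\sigma(T_{j\bmod2}^{L_0+jf/2N})x,x'\bigr).
\]

By the first part of the proof, this series equals $c(\sigma)(x,x')/(1-z)$ plus a polynomial.
Finitely many choices of $L_0$ cover all $L$.
So $(\sigma(T_\eps^L)x,x')=c(\sigma)(x,x')$ for large $L$.
The measures $T^L_\eps$ commute with $\mcK$, so the vectors $\sigma(T_\eps^L)x$ stay in a finite-dimensional space.
This gives the assertion.
The number $c(\sigma)$ is real by self-adjointness.
\end{proof}

\begin{lem}\label{lem:volume}
Both $\mcC_0$ and $\mcC_1$ have volume $\sfm$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:model} (1), the numbers $\nu(X_{ri})$ never lie in $\frac12\Gamma$.
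So the lattice dual to $\mfX^\infty$ is given by $\nu(X_{ri})\geq-s_{ri}-1-\eps$.
It is carried onto $\mfX^\infty$ by multiplying the blocks with $s_{ri}=s_l$ by an element of $K$ of valuation $1+\eps+2s_l$.
For fixed $i$, the total dimension of the $W_r$ with $s_{ri}=s_l$ is the number of $j$ with $s_{ij}=s_l$.
Hence $\mfX^\infty$ has volume $Q^{-2}q^{-\eps nN}$.

In the same way, the off-diagonal parts of the symmetric $S\in\varpi^\eps\bfJ^0$ form a lattice of volume $Q^{-1}q^{-\eps nN}$.
The diagonal parts form $\varpi^\eps\mcO_K^\times$, of volume $(1-q^{-f})q^{-(N-f)/2}q^{-\eps N}$.
The product of the three volumes is $\sfm q^{-\eps N^2}=\sfm|\det Y|^N$.
\end{proof}

\subsection{Endoscopic lifting of the representations $\pi_\eta$}

\begin{thm}\label{thm:main}
Let $F$ be a finite extension of $\Q_2$ and $(K,\eta)$ a datum.
\begin{enumerate}
\item
The group $H_\eta$ is a normal subgroup of $J_\eta$.
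It has a $J_\eta$-invariant character $\theta_\eta$ such that
\[
\theta_\eta\bigl(h(X_0,Y_0)h(X_1,Y_1)\bigr)=\Lambda(Y_0)\Lambda(Y_1)\qquad\text{for all }(X_\eps,Y_\eps)\in\mcC_\eps.
\]
The kernel of $\theta_\eta$ contains every $g\in G$ with $\nu(g-1)>3s_d$.
\item
Exactly one irreducible representation $\rho_\eta$ of $J_\eta$ contains $\theta_\eta$.
Its dimension is $[J_\eta:H_\eta]^{1/2}$.
\item
The representation $\pi_\eta=\cInd_{J_\eta}^G\rho_\eta$ is irreducible supercuspidal.
It is the only irreducible smooth representation of $G$ containing $\theta_\eta$.
\item
The $L$-packet of $\phi_\eta$ is $\{\pi_\eta\}$, and its endoscopic lift to $\GL_{2n+1}(F)$ is $\Pi_\eta$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $E=\sfm^{-2}E_0*E_1$.
By Lemma \ref{lem:volume}, it acts in any unitary representation as an average of unitary operators.
Put $\mathsf P=\pi(E*E^*)$, so that $0\leq\mathsf P\leq1$.
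Apply Theorem \ref{thm:loc} to the sequences $(0,1)$, $(0,1,1,0)$ and $(0,1,1,0,0,1,1,0)$.
With Proposition \ref{prop:scalar}, we get
\begin{equation}\label{eq:partition}
\sum_{g\in G_L}\pi(g)\,\mathsf A\,\pi(g)^{-1}x=x\qquad\text{for }\mathsf A=\pi(E),\ \mathsf P,\ \mathsf P^2,
\end{equation}
for every vector $x$ of $\pi$ and all large $L$.

Since $\mathsf P-\mathsf P^2\geq0$, it follows that $\mathsf P$ is an orthogonal projection.
Its conjugates by $G/J_\eta$ sum to the identity, so they are mutually orthogonal.
Let $\rho$ be the representation of $J_\eta$ on the image of $\mathsf P$.
Then
\[
\pi=\bigoplus_{g\in G/J_\eta}\pi(g)\rho=\cInd_{J_\eta}^G\rho,
\]
and in particular $\rho$ is irreducible.

The image of $\pi(E)$ lies in $\rho$.
So \eqref{eq:partition} gives $(\pi(E)x,x)=(x,x)$ for $x\in\rho$.
By the case of equality in the Cauchy--Schwarz inequality, and by continuity, every operator
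\[
\Lambda(Y_0)\Lambda(Y_1)\,\pi\bigl(h(X_0,Y_0)h(X_1,Y_1)\bigr)
\]
occurring in the average fixes $x$.
Hence $H_\eta$ acts on $\rho$ by a character $\theta_\eta$ with the stated values.
As $H_\eta$ preserves the summand $\rho$, it lies in $J_\eta$.
Normality and invariance follow from the definitions.

Next, let $g\in G$ satisfy $t:=\nu(g-1)>3s_d$.
Fix a triangular pair $(X,Y)\in\mcC_0\times\mcC_1$, and let $Z$ be a symmetric form with $\nu(Z)>2s_d$.
The pair $(X,Y+Z)$ is made triangular by a unipotent $g_1$ with $\nu(g_1-1)>2s_d$.
The resulting pair lies in $\mcC_0\times\mcC_1$ and has the same value of $\Lambda$.
By \eqref{eq:h}, the kernel of $\theta_\eta$ therefore contains
\[
h(X,Y+Z)h(X,Y)^{-1}=1+X(Y+Z)^{-1}Z\,(XY^{-1})^*.
\]
Modulo $\nu\geq2t$, the element $g-1$ is congruent to some $\gamma$ with $\gamma^*=-\gamma$.
The map $XY^{-1}$ has a right inverse with $\nu\geq-s_d/2$.
So $\gamma=(XY^{-1})Z(XY^{-1})^*$ for a symmetric $Z$ with $\nu(Z)\geq t-s_d$.
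The displayed element then agrees with $g$ modulo $\nu\geq2(t-s_d)>t$.
Iterating, we get $g\in\ker\theta_\eta$.
This proves (1).

Now let $\rho'$ be any irreducible representation of $J_\eta$ containing $\theta_\eta$.
Let $\mathsf P_g$ be the action of $g(E*E^*)g^{-1}$ on the unitary induction of $\rho'$ to $G$.
Theorem \ref{thm:loc} gives
\[
\Bigl(\sum_{g\in G_L}\mathsf P_g\Bigr)^j=\sum_{g\in G_L}\mathsf P_g^j\qquad(j\geq1).
\]
The right-hand side is bounded in $j$, so $\sum_{g\in G_L}\mathsf P_g\leq1$.
A $\theta_\eta$-eigenvector is fixed by $\mathsf P_1$, and hence is killed by $\mathsf P_g$ for $g\notin J_\eta$.
As $\mathsf P_g$ is the identity on $g\rho'$, such a vector is orthogonal to $g\rho'$.
So the $\theta_\eta$-eigenspace is exactly $\rho'$.

Thus only $J_\eta$ intertwines $\rho'$, and $\sigma=\cInd\rho'$ is irreducible supercuspidal.
Applying Theorem \ref{thm:loc} to a vector of $\rho'$ gives $c(\sigma)^4=\sfm^4$.
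By Proposition \ref{prop:scalar}, we have $\sigma\cong\pi$.
Comparing $\theta_\eta$-eigenspaces gives $\rho'\cong\rho$.
Therefore $\Ind_{H_\eta}^{J_\eta}\theta_\eta$ is the sum of $\dim\rho$ copies of $\rho$, and $\cInd_{H_\eta}^G\theta_\eta$ is a multiple of $\pi$.
This proves (2) and (3), with $\pi_\eta=\pi$.
Assertion (4) follows from Proposition \ref{prop:GL} (1).
\end{proof}

\begin{cor}\label{cor:all}
The map $(K,\eta)\mapsto\pi_\eta$ is a bijection from the equivalence classes of data to the isomorphism classes of supercuspidal representations of $\Sp_{2n}(F)$ whose $L$-packet is a singleton.
\end{cor}

\begin{proof}
A discrete $L$-packet is a singleton exactly when its parameter is irreducible on $W_F\times\SL_2(\C)$.
By \cite{Xu}, its member is then supercuspidal exactly when $\SL_2(\C)$ acts trivially.
Now apply Proposition \ref{prop:param} and Theorem \ref{thm:main}.
\end{proof}

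We finish by deducing the irreducibility theorem of Henniart--Oi.

\begin{cor}[{\cite{HO}}]\label{cor:ssc}
The simple supercuspidal representations of $\Sp_{2n}(F)$ are the $\pi_\eta$ for which $\phi_\eta$ has Swan conductor $1$.
\end{cor}

\begin{proof}
For such a datum, $K/F$ is totally ramified, $d=1$, and $s_1=1/2N$.
Put $\eta_0=\Tr_{K/F}(\eta)/N$.
The basis $(x-\eta_0^2)^j$, $0\leq j<n$, of $U$ splits the norm, and its norms progress by $-1/N$ modulo $\Z$.
So $\nu$ takes $2n$ values modulo $\Z$ on $W$.
The gaps between them are $1/N$, except for two gaps of $3/2N$ around $0$ and $\frac12$.
Hence $\mcK$ is a pro-$2$ Iwahori subgroup $I^+$, and the next filtration subgroup is
\[
I^{++}=\{g\in G\mid\nu(g-1)>3s_1\}.
\]

The filtration $\mfX^t$ has no positive jump, so $J_\eta=I^+$.
By Theorem \ref{thm:main} (1), $\rho_\eta$ is a character of $I^+/I^{++}$.
Suppose that it were trivial on a simple affine root group.
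Then it would be trivial on the pro-unipotent radical of a maximal parahoric subgroup.
Its induction to that subgroup would have odd dimension and would contain the Steinberg representation, whose dimension is even.
This contradicts the irreducibility of $\pi_\eta$.
So $\rho_\eta$ is affine generic, and $\pi_\eta$ is simple supercuspidal.

Finally, there are $q-1$ such parameters and $q-1$ simple supercuspidal representations (\cite[Section 2]{HO}), so all of the latter occur.
\end{proof}

\end{document}
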